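\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal{G}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{Moser and Torelli theorems for symplectic groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

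\begin{abstract}
We prove a Moser theorem for proper symplectic groupoids. It needs no compactness, and the deformation class only has to vanish at each value of the parameter separately.

We then dispense with the path. We show that compact Lie groupoids are rigid in the $C^1$ topology, and we deduce a local Torelli theorem: all symplectic groupoid structures near a compact one are classified by a period in a finite-dimensional vector space.

Finally, we prove a global Torelli theorem. On a compact groupoid, a multiplicative symplectic form with complete leaf space is determined by its period, up to automorphisms and gauge transformations. Completeness is automatic when the leaves have codimension at most two, and would always be so under the Markus conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we ask how much of a symplectic groupoid $(\G,\omega)\rightrightarrows M$ is determined by its \emph{period}, the class of $\omega$ in the real cohomology $H^3(B\G)$ of the classifying space. We treat first deformations, then all structures near a compact one, and finally forms that are far apart.

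Symplectic groupoids are the global objects of Poisson geometry \cite{We}. Among them the proper ones play the part that compact groups play in Lie theory \cite{Zu,CFM1,CFM2,CFM3}. The usual way to compare two of them is Moser's path method \cite{Mo}. A multiplicative form of it, near an orbit, is used in \cite[Section 8]{CFM1}, and a version for forms on a fixed groupoid is given in \cite{Ca}.

The closest work to ours is that of C\'ardenas, Mestre and Struchiner \cite{CaMS}. They attach to a deformation $(\G_\e,\omega_\e)$ cocycles $\eta_\e$, with classes in a deformation cohomology $H^2_\df(\G_\e,\omega_\e)$. Their main theorem \cite[Thm.~8.5]{CaMS} says that a compact deformation is trivial if and only if the $\eta_\e$ have primitives depending smoothly on $\e$. Here triviality is understood up to isomorphisms and \emph{gauge transformations} $\omega\mapsto\omega+s^*\beta-t^*\beta$, with $\beta$ a closed $2$-form on $M$.

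That theorem requires compactness, smooth primitives and a path. Compactness has since turned out to be very restrictive: it forces the groupoid to be regular \cite{CFM3}. Our first result removes the first two requirements (see Theorem \ref{thm:moser} for details).

\begin{theorem}\label{thm:A}
A proper deformation of symplectic groupoids satisfies $[\eta_\e]=0$ for each $\e$ if and only if it is trivial on every relatively compact open subset of every fibre. In that case, if the deformation is compact, it is trivial over the whole parameter interval.
\end{theorem}

Examples show that neither properness nor the restriction to relatively compact sets can be omitted.

Removing the path takes more work. The rigidity theorems for compact Lie groupoids in \cite{CMS,dHF2} concern smooth families. For this reason the moduli theorem \cite[Thm.~7.8]{CaMS} keeps the underlying groupoid fixed, and \cite[Rem.~7.11]{CaMS} leaves open whether Lie groupoid structures on a compact manifold form a locally path-connected space. We show that they do (Theorem \ref{thm:rigid} and Corollary \ref{cor:lpc}).

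\begin{theorem}\label{thm:B}
Every Lie groupoid structure that is sufficiently $C^1$-close to a compact Lie groupoid $\G$ is isomorphic to $\G$, by a smooth isomorphism which is $C^1$-close to the identity.
\end{theorem}

For actions of a fixed compact group this goes back to Palais \cite{Pa} and Grove--Karcher \cite{GK}. Correcting an approximate morphism by averaging is the method of \cite{GKR,Zu}, and our way of disposing of the obstruction follows \cite{NR}. The extra difficulties here are that the target groupoid and its orbits vary, and that only one derivative is controlled. We obtain smoothness from the metrics of del Hoyo and Fernandes \cite{dHF}.

This yields a description of the full local moduli space (Theorem \ref{thm:local}).

\begin{theorem}[Local Torelli theorem]\label{thm:C}
Let $(\G,\omega)$ be a compact symplectic groupoid. In the space of all symplectic groupoid structures on the manifolds $\G$ and $M$, it has a neighbourhood $\mathcal U$ on which periods induce bijections
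\begin{align*}
\mathcal U/\text{isotopy}&\longrightarrow\mathcal V\subset H^3(B\G,M),\\
\mathcal U/\text{gauge isotopy}&\longrightarrow\mathcal V'\subset\ker\big(H^3(B\G)\to H^3(M)\big)\cong H^2_\df(\G,\omega)
\end{align*}
onto open convex subsets of finite-dimensional vector spaces.
\end{theorem}

It is then natural to drop closeness as well. The leaf space of a regular proper symplectic groupoid is an integral affine orbifold \cite{CFM2}. We call the symplectic form \emph{complete} if this orbifold is geodesically complete. Section \ref{sec:global} proves the following.

\begin{theorem}[Global Torelli theorem]\label{thm:D}
Let $\omega_0,\omega_1$ be multiplicative symplectic forms on a Lie groupoid $\G$. Assume that either
\begin{enumerate}
\item[(a)] $\G$ is compact and $\omega_1$ is complete, or
\item[(b)] $\G$ is regular and $s$-proper, and both forms are complete.
\end{enumerate}
Then $[\omega_0]=[\omega_1]$ in $H^3(B\G)$ if and only if
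\[F^*\omega_1=\omega_0+s^*\beta-t^*\beta\]
for some closed $\beta\in\Omega^2(M)$ and some automorphism $F$ of $\G$ which is homotopic to the identity through groupoid morphisms.
\end{theorem}

No path of symplectic forms from $\omega_0$ to $\omega_1$ is assumed. For bundles of tori the theorem amounts to the classical fact that a complete affine manifold is determined by its holonomy. A related classification is given by the symplectic gerbes of \cite{CFM2}. There the affine orbifold is fixed in advance, and the classification is up to Morita equivalence.

We close with what remains open. One would like Theorem \ref{thm:D}(a) with no completeness hypothesis, and we have neither proved nor disproved this. We do obtain it when the leaves have codimension at most two, and when $\pi_1(M)$ is virtually nilpotent. In general, a counterexample would refute the Markus conjecture, which is open (see \cite{DGH}). In (b) completeness is really needed. We do not know whether regularity is.

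\subsection*{Outline of the paper}
Section 2 collects the results that we use. Section 3 expresses deformation cohomology through periods, and Section 4 proves the Moser theorem. Section 5, which involves no symplectic geometry, establishes rigidity. Sections 6 and 7 contain the local and global Torelli theorems.

\subsection*{Notation and conventions}
Manifolds are Hausdorff and second countable, and all structures are smooth. We write $s,t,m$ for source, target and multiplication, and $\G^{(p)}$ for the space of $p$ composable arrows. The division map $\bar m(p,q)=pq^{-1}$ is defined on the space $\G^{[2]}$ of pairs with equal source. The Lie algebroid is $A$, with anchor $\rho$ and isotropy $\ii=\ker\rho$. A groupoid is \emph{proper} if $(t,s)$ is a proper map, \emph{$s$-proper} if $s$ is, and \emph{regular} if $\rho$ has locally constant rank. Source fibres need not be connected.

\section{Background}

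\subsection{Proper Lie groupoids}
For $k\ge1$, the deformation complex $C^k_\df(\G)$ of \cite{CMS} consists of the smooth maps $c:\G^{(k)}\to T\G$ with $c(g_1,\dots,g_k)\in T_{g_1}\G$ which are \emph{$s$-projectable}: $ds\circ c$ does not depend on $g_1$. In degree zero it is $\Gamma(A)$. In degrees one and two the differential is
\begin{align*}
\delta X(g,h)&=X(g)-d\bar m\big(X(gh),X(h)\big),\\
\delta c(g,h,k)&=c(g,hk)-c(g,h)-d\bar m\big(c(gh,k),c(h,k)\big).
\end{align*}
The $1$-cocycles are the multiplicative vector fields.

A proper groupoid carries a smooth left-invariant family of compactly supported probability densities on its target fibres. Put
\[\Av c\,(g_1,\dots,g_k)=\int_{t^{-1}(s(g_k))}c(g_1,\dots,g_k,h)\,dh.\]
Integrating the formula for $\delta c$ over its last argument gives
\begin{equation}\label{eq:homotopy}
c=\delta\Av c-\Av\delta c,\qquad c\in C^2_\df(\G).
\end{equation}
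We use the following facts about a proper groupoid $\G$.
\begin{enumerate}
\item[(P1)] $H^k_\df(\G)=0$ for $k\geq2$. A multiplicative vector field whose base field lies in $\rho(\Gamma(A))$ is a coboundary \cite[Thm.~6.1]{CMS}.
\item[(P2)] The complex $(C^\infty(\G^{(\bullet)}),\delta)$ is exact in positive degrees \cite{Cr}.
\item[(P3)] The flow of a multiplicative vector field, possibly time-dependent, preserves the groupoid structure. It is defined at $g$ for as long as the base flow is defined at $s(g)$ and $t(g)$ \cite[Section 4]{CMS}.
\item[(P4)] There are Riemannian metrics on $\G^{(2)}$, $\G$ and $M$ for which $\pr_1,m,\pr_2$ and $s,t$ are all Riemannian submersions \cite[Thm.~1]{dHF}.
\end{enumerate}

\subsection{Symplectic groupoids and their deformations}
The spaces $\Omega^q(\G^{(p)})$ form the Bott--Shulman--Stasheff double complex \cite{BSS}. Its total differential is $\delta+(-1)^pd$, where $\delta$ is the alternating sum of pullbacks by face maps; thus $\delta\beta=s^*\beta-t^*\beta$ on $M$. It computes $H^\bullet(B\G)$, and the subcomplex $p\geq1$ computes $H^\bullet(B\G,M)$. A path of groupoid morphisms induces a homotopy of maps of the pair $(B\G,M)$, so its endpoints act in the same way on both cohomologies.

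A form $\sigma$ on $\G$ is \emph{multiplicative} if $\delta\sigma=0$. We write
\[Z(\G)=\{\sigma\in\Omega^2_\mult(\G):d\sigma=0\},\qquad Z_0(\G)=d\,\Omega^1_\mult(\G)+\delta\,\Omega^2_\cl(M).\]
A \emph{symplectic groupoid} is a Lie groupoid with a non-degenerate $\omega\in Z(\G)$. Contraction with $\omega$ gives a quasi-isomorphism $C^\bullet_\df(\G)\to\Omega^1(\G^{(\bullet)})$, under which multiplicative vector fields correspond bijectively to multiplicative $1$-forms \cite[Prop.~4.1]{CaMS}. If $\G$ is proper, then by \cite[Prop.~6.3]{CaMS}
\begin{equation}\label{eq:H2}
H^2_\df(\G,\omega)\cong Z(\G)/Z_0(\G).
\end{equation}

A \emph{deformation} over an open interval $I\ni0$ consists of a Lie groupoid $\tG\rightrightarrows\widetilde M$, an invariant surjective submersion $\widetilde M\to I$, and a smooth family $\omega=(\omega_\e)$ of multiplicative symplectic forms on the fibres $\G_\e\rightrightarrows M_\e$. It is \emph{proper} if $\tG$ is a proper groupoid. It is \emph{compact} if moreover $\widetilde M\to I$ is a proper map, which is the setting where the flows in \cite{CaMS} exist.

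A vector field on $\tG$ is \emph{transverse} if it is $s$-projectable and lifts $\partial/\partial\e$. A proper deformation has a multiplicative transverse field $X$. Indeed, if $X_0$ is any transverse field, then $\delta X_0$ is tangent to the fibres, and $X=X_0-\Av\delta X_0$ is multiplicative by \eqref{eq:homotopy}. For such an $X$, the deformation class of \cite[Prop.~8.1]{CaMS} is given, under \eqref{eq:H2}, by
\begin{equation}\label{eq:eta}
[\eta_\e]=-\big[(\mathcal L_X\omega)|_{\G_\e}\big].
\end{equation}

\section{Deformation cohomology in terms of periods}

It is well known that elements of $Z(\G)$ are $3$-cocycles in the double complex; see \cite[Rem.~5.5]{CaMS}. For proper groupoids the vanishing theorems make this relation exact.

\begin{proposition}\label{prop:periods}
Let $(\G,\omega)$ be a proper symplectic groupoid. Then $\sigma\mapsto[\sigma]$ induces isomorphisms
\[Z(\G)/d\,\Omega^1_\mult(\G)\cong H^3(B\G,M),\qquad Z(\G)/Z_0(\G)\cong\ker\big(H^3(B\G)\to H^3(M)\big).\]
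If $\G$ is compact, these spaces are finite-dimensional.
\end{proposition}

\begin{proof}
A relative $3$-cocycle is a triple $(\sigma,\zeta,f)\in\Omega^2(\G)\oplus\Omega^1(\G^{(2)})\oplus\Omega^0(\G^{(3)})$. Since $\delta f=0$, by (P2) we can subtract a coboundary to make $f=0$. Then $\delta\zeta=0$. As $H^2(\Omega^1(\G^{(\bullet)}))\cong H^2_\df(\G)=0$, we can also make $\zeta=0$. What remains lies in $Z(\G)$.

Suppose that $\sigma\in Z(\G)$ is the coboundary of $(\theta,f)\in\Omega^1(\G)\oplus\Omega^0(\G^{(2)})$. Then $\delta f=0$, and by (P2) we may again assume $f=0$. This leaves $\delta\theta=0$ and $\sigma=-d\theta$, which proves the first isomorphism. The second follows from the exact sequence
\[H^2(M)\to H^3(B\G,M)\to H^3(B\G)\to H^3(M),\]
whose first map is $[\beta]\mapsto[\delta\beta]$. If $\G$ is compact, so is each $\G^{(p)}$, and all columns of the double complex have finite-dimensional cohomology.
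\end{proof}

\begin{corollary}\label{cor:smooth}
Let $(\G,\omega)$ be a proper symplectic groupoid.
\begin{enumerate}
\item A form $\sigma\in Z(\G)$ lies in $Z_0(\G)$ if and only if it restricts to an element of $Z_0(\G|_U)$ for every relatively compact open $U\subset M$.
\item A smooth family $\sigma_\e$ with each $\sigma_\e\in Z_0(\G)$ can be written as $d\theta_\e+\delta\beta_\e$, for smooth families $\theta_\e\in\Omega^1_\mult(\G)$ and $\beta_\e\in\Omega^2_\cl(M)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply de Rham's theorem to each $\G^{(p)}$. It shows that $[\sigma]=0$ in $H^3(B\G)$ exactly when $\sigma$ integrates to zero over every $3$-cycle in the total complex of smooth singular chains on the nerve. Each such cycle lies in the nerve of some $\G|_U$ with $U$ relatively compact. With Proposition \ref{prop:periods}, this gives (1).

These integrals are continuous in $\sigma$, so $Z_0(\G)$ is closed in $\Omega^2(\G)$. Hence $(\theta,\beta)\mapsto d\theta+\delta\beta$ is a continuous surjection between Fr\'echet spaces. Smooth curves lift along any such surjection. This is because $C^\infty(I,V)=C^\infty(I)\,\widehat\otimes_\pi V$ for Fr\'echet $V$, and $\widehat\otimes_\pi$ preserves surjections of Fr\'echet spaces \cite[Thms.~44.1, 50.1 and Prop.~43.9]{Tr}. This gives (2).
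\end{proof}

\section{The Moser theorem for proper deformations}

\begin{definition}
A deformation is \emph{trivial on} an open set $U\subset M_{\e_0}$ if, for $\e$ near $\e_0$, there are smooth families of open embeddings $f_\e:U\to M_\e$, of isomorphisms $F_\e:\G_{\e_0}|_U\to\G_\e|_{f_\e(U)}$ covering them, and of forms $\alpha_\e\in\Omega^2_\cl(U)$, such that
\[F_{\e_0}=\id,\qquad\alpha_{\e_0}=0,\qquad F_\e^*\omega_\e=\omega_{\e_0}+\delta\alpha_\e.\]
It is \emph{trivial} if this holds with $\e_0=0$, $U=M_0$ and each $f_\e$ onto.
\end{definition}

\begin{theorem}\label{thm:moser}
For a proper deformation $(\tG,\omega)$ the following are equivalent.
\begin{enumerate}
\item $[\eta_\e]=0$ in $H^2_\df(\G_\e,\omega_\e)$ for each $\e\in I$.
\item For each $\e_0\in I$, the deformation is trivial on every relatively compact open subset of $M_{\e_0}$.
\end{enumerate}
If these hold and the deformation is compact, then it is trivial over all of $I$.
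\end{theorem}

We first isolate the usual Moser computation.

\begin{lemma}\label{lem:moser}
Let $\sigma_\e$ be a smooth family of multiplicative symplectic forms on $\G$. Suppose that $\dot\sigma_\e=d\theta_\e+\delta\beta_\e$, with $\theta_\e$ and $\beta_\e$ as in Corollary \ref{cor:smooth}. Then the vector fields $Y_\e$ given by $i_{Y_\e}\sigma_\e=-\theta_\e$ are multiplicative. Their flow $\Psi_\e$, with base flow $\psi_\e$, satisfies
\[\Psi_\e^*\sigma_\e=\sigma_0+\delta\int_0^\e\psi_\tau^*\beta_\tau\,d\tau\]
wherever it is defined.
\end{lemma}

\begin{proof}
Multiplicativity of $Y_\e$ follows from that of $\theta_\e$ and $\sigma_\e$. By Cartan's formula, $\frac{d}{d\e}\Psi_\e^*\sigma_\e=\Psi_\e^*(\dot\sigma_\e-d\theta_\e)=\delta\psi_\e^*\beta_\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moser}]
Fix a multiplicative transverse field $X$. To simplify notation take $\e_0=0$.

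Assume (1). Given $U$, choose a relatively compact open $U'\subset M_0$ containing $\overline U$. By (P3), for small $\e$ the flow of $X$ gives isomorphisms $\Theta_\e$ from $\G_0|_{U'}$ onto the restriction of $\G_\e$ to an open set. Put $\sigma_\e=\Theta_\e^*\omega_\e$. By \eqref{eq:eta}, each $\dot\sigma_\e=\Theta_\e^*(\mathcal L_X\omega)$ lies in $Z_0(\G_0|_{U'})$. Corollary \ref{cor:smooth}(2) provides smooth primitives, so Lemma \ref{lem:moser} applies. By (P3) the flow $\Psi_\e$ is defined on $\G_0|_U$ for small $\e$, and $F_\e=\Theta_\e\circ\Psi_\e$ is the required trivialization. In the compact case take $U=U'=M_0$; both flows then exist for all $\e\in I$.

Assume (2). A trivialization on $U$ defines a multiplicative transverse field $X'$ on an open subgroupoid of $\tG$, with $\mathcal L_{X'}\omega=\delta\dot\alpha_0$ on $\G_0|_U$. The field $X-X'$ is multiplicative and tangent to the fibres. Therefore, on $\G_0|_U$,
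\[\mathcal L_X\omega=d\,(i_{X-X'}\omega_0)+\delta\dot\alpha_0\in Z_0(\G_0|_U).\]
Corollary \ref{cor:smooth}(1) now gives $[\eta_0]=0$.
\end{proof}

For a compact deformation, the flow of $X$ identifies all the groups $H^3(B\G_\e)$, and $-[\eta_\e]$ becomes the derivative of $[\omega_\e]$. So a compact deformation is trivial over $I$ exactly when its period is constant.

\begin{example}[Relative compactness is needed]\label{ex:cylinder}
Let $\G=\R\times S^1\rightrightarrows\R$ be the trivial bundle of circles, and let $\omega_\e=(1+\e)\,d(\arctan x)\wedge d\vartheta$. Since $H^3(B\G)=H^3(BS^1)=0$, all deformation classes vanish. But gauge transformations act trivially, and the total area depends on $\e$. So the deformation is not trivial.
\end{example}

\begin{example}[Properness is needed]
Let $K_\e$ be $\R^2$ with the product $(a,b)(a',b')=(a+a',\,b+e^{\e^2a}b')$, and consider the cotangent groupoids $(T^*K_\e,\omega_{\mathrm{can}})$. Near any $\e\neq0$ the family is trivialized by rescaling $a$, so $[\eta_\e]=0$. Also $[\eta_0]=0$, because the family is a smooth function of $\e^2$. For $\e=0$ all orbits are points, whereas for $\e\neq0$ the open orbits are dense. So the deformation is trivial on no non-empty open subset of $M_0$.
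\end{example}

\section{Rigidity of compact Lie groupoids}

Fix compact manifolds $\G$ and $M$. A Lie groupoid structure on them is determined by its source map and by the graph of its multiplication, a compact submanifold of $\G^3$. The $C^k$ topologies on maps and on compact submanifolds thus define a $C^k$ topology on the set of structures, for $1\le k\le\infty$.

\begin{theorem}\label{thm:rigid}
A compact Lie groupoid $\G$ has a $C^1$-neighbourhood $\mathcal W_0$ with Lie groupoid isomorphisms $\Phi_{\G'}:\G\to\G'$, for $\G'\in\mathcal W_0$, such that:
\begin{enumerate}
\item $\Phi_\G=\id$, and $\Phi_{\G'}\to\id$ in $C^1$ as $\G'\to\G$ in $C^1$;
\item $\G'\mapsto\Phi_{\G'}$ is continuous for the $C^\infty$ topologies.
\end{enumerate}
\end{theorem}

We reduce this to a fixed point equation and then prove two lemmas about its solution. Throughout, $\G$ carries the metrics of (P4), and $\delta$ and $\Av$ refer to the fixed structure $\G$.

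\subsection{The fixed point equation}
Let $\G'$ have source $s'$ close to $s$. Let $\kappa(g)$ be the endpoint of the $s$-horizontal lift at $g$ of the short geodesic from $s(g)$ to $s'(g)$. Then $s\circ\kappa=s'$. The map $\kappa$ depends continuously on $s'$ in every $C^k$ topology, and it is the identity when $s'=s$. So it is a diffeomorphism when $s'$ is $C^1$-close to $s$.

Transporting $\G'$ by $\kappa$, we may and do assume that $s'=s$. The graph of division is a permutation of the graph of multiplication. Hence the division map $\bar m':\G^{[2]}\to\G$ of $\G'$ is now $C^1$-close to $\bar m$.

Next define $\Sigma:T\G\to\G$. Given $v\in T_g\G$, follow for unit time the geodesic of the source fibre whose velocity is the vertical part of $v$. Then follow the horizontal lift of $\tau\mapsto\exp(\tau\,ds(v))$, $0\le\tau\le1$. The restriction $\Sigma_g$ to $T_g\G$ sends $0$ to $g$ with derivative the identity, and
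\begin{equation}\label{eq:sigma}
s\circ\Sigma=\exp\circ\,ds.
\end{equation}
We write $\Sigma_g^{-1}$ for its local inverse near $g$.

Let $W\to\G^{(2)}$ be the vector bundle with fibres
\[W_{g,h}=\{(v,w)\in T_{gh}\G\times T_h\G:\ ds(v)=ds(w)\},\]
normed by $\max(|v|,|w|)$. Let $W(r)$ be its closed disc bundle of radius $r$. By \eqref{eq:sigma}, $\Sigma v$ and $\Sigma w$ have the same source. So for small $r$, and $\bar m'$ near $\bar m$, we can define $\mu$ and $R$ on $W(r)$ by
\[\mu_{g,h}(v,w)=\Sigma_g^{-1}\bar m'(\Sigma v,\Sigma w)=d\bar m(v,w)+R_{g,h}(v,w)\in T_g\G.\]

When $\bar m'=\bar m$, the remainder $R$ and all its first derivatives vanish along the zero section. In general $R$ depends continuously on $\bar m'$ in $C^1$. We can therefore fix $r$ so that, for all $\bar m'$ sufficiently $C^1$-close to $\bar m$, the fibre derivative of $R$ satisfies
\begin{equation}\label{eq:half}
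|\partial R|\le\tfrac12\quad\text{on }W(r).
\end{equation}
The number $a=\sup|R_{g,h}(0,0)|$ tends to zero as $\bar m'\to\bar m$. We require $(2L+2)a\le r$, where $L$ bounds the norm of $d\bar m$ on $W$.

By \eqref{eq:sigma}, $ds\,\mu_{g,h}(v,w)=\exp_{t(h)}^{-1}t'(\Sigma w)$, which does not depend on $g$ or $v$. The same is true of $ds\,d\bar m(v,w)=dt(w)$. Consequently, for $X\in C^1_\df(\G)$ with supremum norm $\|X\|\le r$, the formula
\[R(X)(g,h)=R_{g,h}\big(X(gh),X(h)\big)\]
defines an element of $C^2_\df(\G)$. The equation we solve is
\[X=\mathcal TX,\qquad\text{where }\ \mathcal TX=\Av R(X).\]

\subsection{Solving the equation}

\begin{lemma}\label{lem:fixed}
The operator $\mathcal T$ has a unique fixed point $X\in C^1_\df(\G)$ with $\|X\|\le r$. It satisfies $\|X\|\le2a$ and depends continuously on $\bar m'$ in the $C^\infty$ topologies. It tends to zero in $C^1$ as $\bar m'\to\bar m$ in $C^1$.
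\end{lemma}

\begin{proof}
Averaging does not increase the supremum norm. By \eqref{eq:half}, $\mathcal T$ is a contraction with constant $\frac12$ on the ball of radius $r$, and it preserves the ball of radius $2a$. So the smooth fields $X_n=\mathcal T^n0$ converge uniformly, and the limit depends continuously on $\bar m'$ in $C^0$. We must bound their derivatives.

Put $|X|_k=\sup_{|u|\le1}|\nabla^kX(u,\dots,u)|$. By polarization and the Ricci identities, $|X|_0,\dots,|X|_k$ control the $C^k$ norm. We claim that for $\|X\|\le2a$ and $k\geq1$,
\begin{equation}\label{eq:tame}
|\mathcal TX|_k\le\tfrac12|X|_k+C_k,
\end{equation}
where $C_k$ depends only on upper bounds for $\|X\|_{C^{k-1}}$ and $\|R\|_{C^k}$. The point is that the first coefficient does not grow with $k$.

Let $\gamma$ be a geodesic in $\G$ with $\gamma(0)=g$ and $|\dot\gamma|\le1$. Let $c_h$ be its horizontal lift through $(g,h)$ for $\pr_1:\G^{(2)}\to\G$. These lifts identify the fibres of $\pr_1$ along $\gamma$, so
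\[\mathcal TX(\gamma(\tau))=\int_{t^{-1}(s(g))}R\big(e_h(\tau)\big)\,d\varrho_\tau(h),\qquad e_h=\big(X\circ m\circ c_h,\ X\circ\pr_2\circ c_h\big).\]
Here $\varrho_\tau$ is a smooth family of probability densities which does not depend on $X$ or $R$.

Fix a connection on $W$ and differentiate covariantly $k$ times at $\tau=0$. The only term containing $k$-th derivatives of $X$ is the average of $\partial R\,(D^ke_h/d\tau^k)$. Up to terms linear in lower derivatives of $X$,
\[D^ke_h/d\tau^k=\big(\nabla^kX(u_1,\dots,u_1),\ \nabla^kX(u_2,\dots,u_2)\big),\]
where $u_1=dm(\dot c_h)$ and $u_2=d\pr_2(\dot c_h)$. By (P4), $|\dot c_h|\le1$, and hence $|u_1|,|u_2|\le1$. Together with \eqref{eq:half}, this proves \eqref{eq:tame}.

By induction on $k$ and $n$ we get $|X_n|_k\le2C_k$. By the Arzel\`a--Ascoli theorem the $X_n$ converge in $C^\infty$, and the limit $X$ satisfies the same bounds. These bounds are uniform when $\bar m'$ runs through a sequence converging in $C^\infty$. So continuity in $C^0$ implies continuity in $C^\infty$.

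Finally, for $k=1$ the remaining terms are bounded by a fixed multiple of
\[a+\sup_{W(2a)}|\nabla^{\mathrm{hor}}R|,\]
where $\nabla^{\mathrm{hor}}R$ is the horizontal derivative. This tends to zero as $\bar m'\to\bar m$ in $C^1$, because the limiting remainder has vanishing first derivatives along the zero section. Hence $|X|_1\to0$.
\end{proof}

\begin{lemma}\label{lem:morphism}
For the fixed point $X$, the map $\phi=\Sigma\circ X$ is a groupoid morphism $\G\to\G'$.
\end{lemma}

\begin{proof}
The failure of $\phi$ to be a morphism is measured by $\Delta=R(X)-\delta X\in C^2_\df(\G)$. Indeed $X(g)+\Delta(g,h)=\mu_{g,h}(X(gh),X(h))$, that is,
\begin{equation}\label{eq:defect}
\Sigma\big(X(g)+\Delta(g,h)\big)=\bar m'\big(\phi(gh),\phi(h)\big).
\end{equation}
Note that $|X(g)+\Delta(g,h)|\le2aL+2a\le r$. Since $X=\Av R(X)$ and $\delta\Delta=\delta R(X)$, equation \eqref{eq:homotopy} gives
\begin{equation}\label{eq:kuranishi}
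\Delta=-\Av\delta\Delta.
\end{equation}

Now use associativity in $\G'$, in the form $\bar m'(\bar m'(p,z),\bar m'(q,z))=\bar m'(p,q)$. We apply it to $p=\phi(ghk)$, $q=\phi(hk)$ and $z=\phi(k)$, which have the same source by \eqref{eq:sigma}. By \eqref{eq:defect} it reads
\[\mu_{g,h}\big(X(gh)+\Delta(gh,k),\,X(h)+\Delta(h,k)\big)=X(g)+\Delta(g,hk).\]
Subtracting $\mu_{g,h}(X(gh),X(h))=X(g)+\Delta(g,h)$, we obtain
\[\delta\Delta(g,h,k)=R_{g,h}\big(X(gh)+\Delta(gh,k),X(h)+\Delta(h,k)\big)-R_{g,h}\big(X(gh),X(h)\big).\]
Both arguments of $R$ lie in $W(r)$, so $\|\delta\Delta\|\le\frac12\|\Delta\|$ by \eqref{eq:half}. With \eqref{eq:kuranishi} this forces $\Delta=0$. Then \eqref{eq:defect} says that $\phi(gh)=\phi(g)\phi(h)$ in $\G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The morphism $\phi$ covers $\exp\circ V$, where $V$ is the $s$-projection of $X$. By Lemma \ref{lem:fixed}, both maps are $C^1$-close to the identity, so they are diffeomorphisms. Undoing the initial reduction, we set $\Phi_{\G'}=\kappa^{-1}\circ\phi$. Properties (1) and (2) follow from Lemma \ref{lem:fixed}, noting that $a=0$ when $\G'=\G$.
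\end{proof}

\begin{corollary}\label{cor:lpc}
Let $1\le k\le\infty$. Every structure sufficiently $C^k$-close to $\G$ is joined to $\G$ by a smooth path of structures that stays in a prescribed $C^k$-neighbourhood. In particular, the space of Lie groupoid structures on compact manifolds $\G$, $M$ is locally path-connected.
\end{corollary}

\begin{proof}
As $\G'\to\G$ in $C^k$, we have $\Phi_{\G'}\to\id$ in $C^k$. For $k=1,\infty$ this is Theorem \ref{thm:rigid}. For the other $k$, argue by induction as in the last paragraph of the proof of Lemma \ref{lem:fixed}: the constant in \eqref{eq:tame} tends to zero when $X\to0$ in $C^{k-1}$ and $\bar m'\to\bar m$ in $C^k$. Indeed, each remaining term either contains a derivative of $X$ of order less than $k$, or is a purely horizontal derivative of $R$, which vanishes on the zero section in the limit.

Join $\Phi_{\G'}$ and its base map to the identity along short geodesics. This gives paths of diffeomorphisms that stay $C^k$-close to the identity. Transport the structure of $\G$ along them.
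\end{proof}

\section{The local Torelli theorem}

Let $(\G,\omega)$ be a compact symplectic groupoid. We consider all symplectic groupoid structures $(\G',\omega')$ on the manifolds $\G$ and $M$. Neighbourhoods refer to the $C^1$ topology on $\G'$ and the $C^0$ topology on $\omega'$. Paths are required to be continuous in $C^\infty$.

\begin{definition}
A \emph{gauge isotopy} in a set $\mathcal U$ of structures is a path $(\G_\tau,\omega_\tau)$ in $\mathcal U$, together with a path of isomorphisms $F_\tau:\G_0\to\G_\tau$, such that $F_0=\id$ and $F_\tau^*\omega_\tau-\omega_0\in\delta\,\Omega^2_\cl(M)$. It is an \emph{isotopy} if $F_\tau^*\omega_\tau=\omega_0$.
\end{definition}

\begin{theorem}\label{thm:local}
There is a neighbourhood $\mathcal U$ of $(\G,\omega)$ on which the map
\[\Per:\mathcal U\to H^3(B\G,M),\qquad\Per(\G',\omega')=[\Phi_{\G'}^*\omega'],\]
has open convex image, and its fibres are the isotopy classes in $\mathcal U$. Its composite with the surjection $H^3(B\G,M)\to H^2_\df(\G,\omega)$ also has open convex image, and the fibres of the composite are the gauge isotopy classes in $\mathcal U$.
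\end{theorem}

\begin{proof}
Let $\mathcal W$ be the path component of $\G$ in $\mathcal W_0$. It is a $C^1$-neighbourhood of $\G$ by Corollary \ref{cor:lpc}. Let $\mathcal C\subset Z(\G)$ be an open $C^0$-ball around $\omega$ consisting of non-degenerate forms. Put
\[\mathcal U=\{(\G',\omega'):\ \G'\in\mathcal W,\ \ \Phi_{\G'}^*\omega'\in\mathcal C\}.\]
This is a neighbourhood of $(\G,\omega)$ by Theorem \ref{thm:rigid}(1). The two images in the statement are images of $\mathcal C$ under linear surjections onto finite-dimensional spaces, by Proposition \ref{prop:periods}. So they are open and convex.

Given a gauge isotopy in $\mathcal U$, the maps $P_\tau=\Phi_{\G_\tau}^{-1}F_\tau\Phi_{\G_0}$ form a path of automorphisms of $\G$ starting at the identity. They therefore act trivially on $H^3(B\G,M)$. Moreover
\[P_\tau^*\big(\Phi_{\G_\tau}^*\omega_\tau\big)-\Phi_{\G_0}^*\omega_0=\Phi_{\G_0}^*(F_\tau^*\omega_\tau-\omega_0).\]
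Hence $\Per$ is constant along isotopies, and its image in $H^2_\df(\G,\omega)$ is constant along gauge isotopies.

Conversely, let $(\G',\omega')\in\mathcal U$, and choose a path $\G_\tau$ in $\mathcal W$ from $\G'$ to $\G$. Transporting $\omega'$ by $\Phi_{\G_\tau}\Phi_{\G'}^{-1}$ gives an isotopy in $\mathcal U$ that ends at $(\G,\Phi_{\G'}^*\omega')$. It remains to compare two forms $\sigma_0,\sigma_1\in\mathcal C$ on $\G$. If they have the same class in $H^2_\df(\G,\omega)$, then $\sigma_1-\sigma_0=d\theta+\delta\beta$ with $\theta$ multiplicative and $\beta$ closed. If they have the same class in $H^3(B\G,M)$, we can take $\beta=0$. The segment from $\sigma_0$ to $\sigma_1$ lies in $\mathcal C$, and Lemma \ref{lem:moser} makes it a gauge isotopy, respectively an isotopy.
\end{proof}

\begin{example}
For the pair groupoid of a closed connected symplectic manifold, $B\G$ is contractible. So $H^3(B\G,M)=H^2(M)$ and $H^2_\df(\G,\omega)=0$. We recover Moser's classification of nearby symplectic forms by their cohomology class \cite{Mo}.
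\end{example}

\section{The global Torelli theorem}\label{sec:global}

For forms that are far apart, the segment joining them may leave the non-degenerate locus, and Lemma \ref{lem:moser} no longer applies. We replace the Moser isotopy by a path of \emph{morphisms}, obtained by following geodesics of the leaf space. Only the endpoints of this path need be invertible.

\subsection{The transverse affine structure}
Let $\G$ be a regular $s$-proper groupoid admitting a multiplicative symplectic form. This includes all compact symplectic groupoids, since they are regular \cite{CFM3}. The results we quote from \cite{CFM2,CFM3} are stated for connected source fibres. We apply them to the union of the identity components of the source fibres, which is an open and closed subgroupoid. Its orbits are the \emph{leaves}, and we let $\mathcal B$ be the leaf space.

Put $E=\ii^*$, a representation of $\G$. For $\omega\in Z(\G)$ define $\lambda_\omega:TM\to E$ by
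\[\langle\lambda_\omega(w),\xi\rangle=\omega(w,\xi),\qquad w\in T_xM\subset T_{1_x}\G,\quad\xi\in\ii_x.\]
Since $ds$ and $dt$ vanish on $\ii$, we have $\lambda_{\delta\beta}=0$. If $\omega$ is symplectic, then $\lambda_\omega$ induces an isomorphism of representations $TM/\rho(A)\cong E$. We use the following facts from \cite[Sections 2 and 3]{CFM2}.
\begin{itemize}
\item The identity components of the isotropy groups form a bundle of tori. The kernels of their exponential maps form a smooth $\G$-invariant bundle of lattices $\Lambda\subset\ii$. This makes $\ii$ and $E$ flat bundles, independently of any form.
\item For symplectic $\omega$, in a local frame of $\Lambda$ one has $\lambda_\omega=dq$, where $q$ is a submersion defining the foliation by leaves. The maps $q$ make $\mathcal B$ an integral affine orbifold.
\end{itemize}
Recall that $\omega$ is \emph{complete} if this affine orbifold is geodesically complete.

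A splitting $\ell_0:E\to TM$ of $\lambda_\omega$ determines a vector field on $E$, its \emph{spray}. The integral curves of the spray are the curves $(x(\tau),v(\tau))$ with $v$ parallel and $\dot x=\ell_0(v)$. They project to geodesics of $\mathcal B$. The projection $E\to T\mathcal B$ is proper, because $\G$ is $s$-proper. Thus, \emph{if $\omega$ is complete, the spray of every splitting is complete}.

\begin{lemma}\label{lem:spray}
Let $\omega$ be complete, and let $\mathcal E=\G\ltimes E$ be the action groupoid, with projection $p:\mathcal E\to\G$. There is a complete multiplicative vector field $S$ on $\mathcal E$ whose base field is the spray of a splitting $\ell_0$ of $\lambda_\omega$.
\end{lemma}

\begin{proof}
Use the metrics of (P4). Over an orbit $O$, consider the orthogonal complements of the tangent spaces of $(\G|_O)^{(2)}$, $\G|_O$ and $O$. Call them $N^{(2)}$, $N$ and $N^{(0)}$. They are smooth subbundles, by regularity. Each of the three submanifolds is the preimage of the next under every face map. So every face map restricts to fibrewise isomorphisms $N^{(2)}\to N$ or $N\to N^{(0)}$.

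It follows, as in \cite{dHF}, that $N$ is closed under multiplication. Indeed, let $u_1,u_2\in N$ be composable, and lift $u_2$ along $\pr_2$ to $N^{(2)}$. The first component of the lift lies in $N$ and has the same source as $u_1$, so it equals $u_1$. Thus $(u_1,u_2)\in N^{(2)}$ and $dm(u_1,u_2)\in N$.

For $(g,v)\in\mathcal E$, let $\ell(g,v)$ be the unique vector in $N_g$ with $\lambda_\omega(ds\,\ell(g,v))=v$. By the above and the equivariance of $\lambda_\omega$, the map $\ell:\mathcal E\to T\G$ is a groupoid morphism. Its base map is a splitting $\ell_0$.

Let $S(g,v)$ be the horizontal lift of $\ell(g,v)$ to the flat bundle $\mathcal E=s^*E\to\G$. The action of $\G$ preserves $\Lambda$, so it is locally constant in lattice frames. Hence $S$ is multiplicative. Its base field is the spray of $\ell_0$, which is complete. Since $\mathcal E$ is proper, $S$ is complete by (P3).
\end{proof}

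\subsection{Proof of Theorem \ref{thm:D}}
If $F$ and $\beta$ exist, the periods agree by homotopy invariance. Conversely, assume $[\omega_0]=[\omega_1]$. By Proposition \ref{prop:periods},
\[\omega_0=\omega_1+d\theta+\delta\beta_0,\qquad\theta\in\Omega^1_\mult(\G),\quad\beta_0\in\Omega^2_\cl(M).\]
Write $\lambda_i=\lambda_{\omega_i}$. Take $S$ and $\ell_0$ from Lemma \ref{lem:spray} applied to $\omega_1$, and let $\Psi_\tau$ be the flow of $S$.

\medskip\noindent\textbf{Step 1: a path of morphisms.}
Since $\theta$ is multiplicative, $v=\theta|_\ii$ is an invariant section of $E$. So $j(g)=(g,v(s(g)))$ is a morphism $\G\to\mathcal E$. Define morphisms
\[F_\tau=p\circ\Psi_\tau\circ j:\G\to\G,\qquad0\le\tau\le1,\]
with base maps $f_\tau$. Then $F_0=\id$. Each of $j$, $\Psi_\tau$ and $p$ maps source fibres diffeomorphically onto source fibres, and hence so does $F_\tau$. In particular $dF_\tau:A_x\to A_{f_\tau(x)}$ is an isomorphism.

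A morphism sends $\Lambda$ into $\Lambda$. By continuity in $\tau$, the map $dF_\tau:\ii_x\to\ii_{f_\tau(x)}$ is therefore parallel transport along $\tau\mapsto f_\tau(x)$.

\medskip\noindent\textbf{Step 2: the pullback of $\omega_1$.}
Cartan's formula gives $\frac{d}{d\tau}F_\tau^*\omega_1=d\theta_\tau$, where
\[\theta_\tau(w)=\omega_1\big(\partial_\tau F_\tau(g),\,dF_\tau(w)\big),\qquad w\in T_g\G.\]
The form $\theta_\tau$ is multiplicative, because $\partial_\tau F_\tau:\G\to T\G$ and $dF_\tau$ are morphisms.

At a unit $x$ we have $\partial_\tau F_\tau=\ell_0(v_\tau)$, where $v_\tau=\Psi_\tau(v(x))$ is parallel along $f_\tau(x)$. For $\xi\in\ii_x$, Step 1 then gives
\[\theta_\tau(\xi)=\langle v_\tau,dF_\tau(\xi)\rangle=\langle v(x),\xi\rangle=\theta(\xi).\]
So the multiplicative form $\theta'=\int_0^1\theta_\tau\,d\tau-\theta$ vanishes on $\ii$.

Write $\theta'=i_Y\omega_1$, with $Y$ multiplicative. The base field of $Y$ takes values in $\ker\lambda_1=\rho(A)$, and by regularity it belongs to $\rho(\Gamma(A))$. By (P1), $Y$ is a coboundary, so $\theta'=\delta\gamma$ for some $\gamma\in\Omega^1(M)$. Writing $F=F_1$ and $f=f_1$, we conclude that
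\begin{equation}\label{eq:pullback}
F^*\omega_1=\omega_1+d\theta+\delta d\gamma=\omega_0+\delta(d\gamma-\beta_0).
\end{equation}
It remains to show that $F$ is invertible. By Step 1, it suffices to show that $f$ is a diffeomorphism.

\medskip\noindent\textbf{Step 3: $f$ is a local diffeomorphism.}
Identify $f^*E$ with $E$ by the flat isomorphism dual to $dF|_\ii$. Then \eqref{eq:pullback} gives
\begin{equation}\label{eq:lambda}
\lambda_1\circ df=\lambda_0.
\end{equation}
Suppose that $df(w)=0$. Then $\lambda_0(w)=0$, so $w=\rho(b)$ for some $b\in A$. Now $\rho(dF(b))=df(w)=0$. Since $dF$ is bijective both on $A$ and on $\ii$, it follows that $b\in\ii$. Hence $w=0$.

\medskip\noindent\textbf{Step 4: $f$ is a covering.}
In case (a) this follows from Step 3 and compactness. In case (b) we show that two kinds of paths lift along $f$, from any starting point above their origin.

The first kind are paths in a leaf. Such a path lifts along $t$ to a source fibre, and $F$ is a diffeomorphism on source fibres. The second kind are projections to $M$ of integral curves of the spray of $\ell_0$. By \eqref{eq:lambda}, $(df)^{-1}\circ\ell_0$ is a splitting of $\lambda_0$. Its spray is complete because $\omega_0$ is, and its integral curves provide the lifts. Both classes of paths are closed under reversal.

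Given $y\in M$, take a small ball $P$ around $y$ in its leaf. The time-one flow of the spray, followed by the projection to $M$, maps a small disc bundle in $E|_P$ diffeomorphically onto a neighbourhood $U$ of $y$. Each point of $U$ is thus joined to $y$ by a radial path in $P$ followed by a path of the second kind, depending continuously on the point. Lifting these paths and their reverses identifies $f^{-1}(U)$ with $U\times f^{-1}(y)$. So $f$ is a covering.

Finally, $f$ is homotopic to the identity. It therefore preserves each component of $M$ and is surjective on its fundamental group. A covering with these properties is a diffeomorphism. \hfill$\square$

\subsection{On the hypotheses}
The Markus conjecture asserts that a closed affine manifold with a parallel volume form is complete.

\begin{corollary}\label{cor:markus}
Let $\G$ be a compact groupoid with $M$ connected. The conclusion of Theorem \ref{thm:D} holds for all multiplicative symplectic forms $\omega_0,\omega_1$ on $\G$ in each of these cases:
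\begin{enumerate}
\item the leaves have codimension $n\le2$;
\item $\pi_1(M)$ is virtually nilpotent;
\item the Markus conjecture holds for closed integral affine manifolds of dimension $n$, the codimension of the leaves.
\end{enumerate}
\end{corollary}

\begin{proof}
We show that $\omega_1$ is complete. Regard $\mathcal B$ as an effective orbifold. Its local groups embed in $GL_n(\Z)$ through the linear holonomy. The kernel of reduction modulo $3$ is torsion-free and lies in $SL_n(\Z)$. So the corresponding finite cover $\mathcal B'$ is a closed integral affine manifold with a parallel volume form. It is complete if and only if $\mathcal B$ is, which settles (3).

By \cite{FGH}, a closed affine manifold with nilpotent holonomy and parallel volume is complete. In case (1), $\mathcal B'$ is a point, a circle or a $2$-torus \cite{Be}, so its holonomy is abelian. In case (2), $\pi_1(M)$ surjects onto the orbifold fundamental group of $\mathcal B$, since the leaves are connected. So a finite cover of $\mathcal B'$ has nilpotent holonomy.
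\end{proof}

Case (1) includes the compact integrations constructed in \cite{MT,Zw}, whose leaf spaces are circles and $2$-tori.

\begin{remark}
In Theorem \ref{thm:D}(b), completeness of one form is not enough. On the groupoid of Example \ref{ex:cylinder}, the form $dx\wedge d\vartheta$ is complete and has infinite area. The form $d(\arctan x)\wedge d\vartheta$ has the same period and finite area.
\end{remark}

\begin{remark}
In contrast with Theorem \ref{thm:local}, the gauge term in Theorem \ref{thm:D} cannot be removed by assuming equality in $H^3(B\G,M)$. Automorphisms of a pair groupoid come from diffeomorphisms of the base. So such a statement would make cohomologous symplectic forms on a closed manifold diffeomorphic, and McDuff's examples \cite{Mc} show that this is false.
\end{remark}

\end{document}
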